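# The Rechester–Rosenbluth law for diffusion along chaotic field lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let heat diffuse along the lines of a magnetic field with conductivity $1$ and across them with conductivity $\varepsilon^2$. Rechester and Rosenbluth predicted in 1978 that, if the lines are chaotic, the effective transversal conductivity is about $D\lambda/|\ln\varepsilon|$, where $D$ is the diffusivity of the lines and $\lambda$ is their Lyapunov exponent. We prove this law, with its exact constant, for homogeneous random fields in $\mathbf R^3$ made of independent layers, and for mixing Anosov fields on closed three-manifolds. The proof averages along the leaves of the magnetic foliation over windows of logarithmic length.

## 1. Introduction and set-up

In a magnetized plasma, heat travels far more easily along the field lines than across them. The conductivity matrix of a divergence-free field $B$ is
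$$A_\varepsilon=(1-\varepsilon^2)\frac{B\otimes B}{|B|^2}+\varepsilon^2 I .$$
Thus $\operatorname{div}(A_\varepsilon\nabla)$ generates a diffusion on the leaves of a one-dimensional foliation, with a small transversal perturbation. Suppose that the lines wander sideways with diffusivity $D$ and separate at exponential rate $\lambda$. Rechester and Rosenbluth [16] argued that a particle forgets its line after a distance $|\ln\varepsilon|/\lambda$, and hence that the large-scale transversal conductivity should be
$$\kappa_\varepsilon\approx \frac{D\lambda}{|\ln\varepsilon|}.\tag{1}$$
This is larger than every positive power of $\varepsilon$.

Formula (1) is a standard tool in fusion research and astrophysics; see Krommes, Oberman and Kleva [14], the review by Isichenko [11], and Chandran and Cowley [4]. Those derivations are heuristic. Helander, Hudson and Paul [9] formulated variational bounds for conduction in irregular fields. Drivas, Ginsberg and Grayer [6] obtained rigorous estimates for integrable and nearly integrable fields. We know of no earlier proof of (1), even as an order of magnitude.

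Our starting point is the averaging principle of Gonzales-Gargate and Ruffino [8] for transversally perturbed foliated diffusions. They replace the perturbed motion by the leafwise one on windows whose length is a power of $|\ln\varepsilon|$, and apply the ergodic theorem on each window. Their error term is the rate of ergodic convergence at that length. In the present problem the leafwise average vanishes, and the conductivity comes from this error term. Averaging over the longest admissible window gives the sharp upper bound.

For the lower bound we build a heat current from two passive scalars, carried in opposite directions along the lines. Its energy is controlled by a sharp upper bound in Batchelor's logarithmic law [1]. That law was proved up to constants, for stochastic fluids on the torus, by Bedrossian, Blumenthal and Punshon-Smith [2]. Pairing a trial temperature with a trial current is classical; see [7, 9].

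*The set-up.* Write points of $\mathbf R^3$ as $(x,z)$ with $x\in\mathbf R^2$. Let
$$B=(b,1),\qquad b=(-\partial_2\psi,\partial_1\psi),$$
where $\psi(x,z)$ is a jointly measurable random function. Its *layers* are $\psi_n(x,z)=\psi(x,n+z)$, for $0\le z<1$ and $n\in\mathbf Z$. The field line through $(x,0)$ is $z\mapsto(\varphi_z(x),z)$, and each $\varphi_z$ preserves area. We assume:

* **(H1)** The layers are independent and identically distributed. The function $\psi$ is $C^3$ in $x$, and it and its $x$-derivatives up to order three are bounded by a deterministic constant.
* **(H2)** The law of a layer is invariant under translations in $x$ and has finite range of dependence in $x$.
* **(H3)** The law of $\varphi_1(0)$ is not singular with respect to Lebesgue measure.

The field $b$ need not be small. Define
$$D=\tfrac12\mathbb E[\varphi_1(0)\otimes\varphi_1(0)],\qquad \lambda=\lim_{n\to\infty}\tfrac1n\mathbb E\ln\|d\varphi_n(0)\|,\qquad m=\int_0^1\mathbb E|B(0,z)|^2dz .$$

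Fix $\xi\in\mathbf R^2\setminus\{0\}$. A random function $u(x,z)$ is *admissible* if it is bounded and Lipschitz, with deterministic constants, and depends equivariantly on $\psi$ under translations by $\mathbf R^2\times\mathbf Z$. With $T=\xi\cdot x+u$, put
$$\mathcal E_\varepsilon(u)=\mathbb E\int_{[0,1]^3}\nabla T\cdot A_\varepsilon\nabla T,\qquad \kappa_\varepsilon(\xi)=\inf_u\mathcal E_\varepsilon(u).\tag{2}$$
This is the usual formula for the homogenized conductivity in the direction $\xi$ [12].

Theorem 4.1 states that $|\ln\varepsilon|\,\kappa_\varepsilon(\xi)\to(\lambda/m)\,\xi\cdot D\xi>0$. The factor $m$ is close to $1$ for the weak fields $b$ considered in [16]. Section 2 compares neighbouring lines, and Section 3 constructs the trial temperature and current. Section 4 contains the theorem, an example, and the deterministic counterpart, Theorem 4.3. Fields in which chaotic regions coexist with invariant tori are not treated.

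## 2. Preliminary results

*The coordinate system.* We parametrize each line by its thermal resistance
$$s_x(z)=\int_0^z|B(\varphi_t(x),t)|^2dt,$$
and write $Z_x$ for the inverse function of $s_x$. Note that $1\le s_x'\le C$. Constants $C,c>0$ never depend on $\varepsilon$, which is always taken small.

A random variable $g=g(\psi)$ is identified with the stationary field $g(x)=g(\psi(x+\cdot,\cdot))$. The norm and scalar product of random variables are those of $L^2(\mathbb P)$. Following the line through one layer defines the operator
$$Ug=g\big(\psi(\varphi_1(0)+\cdot,\,1+\cdot)\big).$$
The displacement and the resistance of one layer are
$$f=\xi\cdot\varphi_1(0),\qquad R=s_0(1).$$
Set $f_k=U^kf$, $R_k=U^kR$ and $\sigma^2=\mathbb Ef^2=2\,\xi\cdot D\xi$. By (H3), $\sigma>0$.

Let $S_\ell$ be the square of the operator that averages $g(x)$ over $|x|\le\ell/2$. It is self-adjoint, $0\le S_\ell\le1$, and $\|\nabla S_\ell g\|_\infty\le C\|g\|_\infty/\ell$. Its kernel is a radial probability density supported in $|x|\le\ell$.

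**Lemma 2.1.** *For every $z$ and every integrable $g$,*
$$\mathbb E\,g(\varphi_z(0))=\mathbb E\,g.\tag{3}$$
*The layers seen from the line, $\eta_n=\psi_n(\varphi_n(0)+\cdot,\cdot)$, $n\in\mathbf Z$, are i.i.d., and $U$ acts on them as the shift. In particular $U$ is unitary and $\mathbb ER=m$.*

*Proof.* It suffices to prove (3) for bounded $g$. The field $g(\varphi_z(x))$ is stationary. Since $\varphi_z$ preserves area and has bounded displacement, the integrals of $g\circ\varphi_z$ and $g$ over a disc of radius $t$ differ by $O(t)$. Take expectations, divide by the area and let $t\to\infty$.

For $n\ge0$, the point $\varphi_n(0)$ depends only on $\psi_0,\dots,\psi_{n-1}$. Given these layers, $\eta_n$ therefore has the law of $\psi_0$. For $n<0$, condition on $\psi_{n+1},\dots,\psi_{-1}$ and translate by $\varphi_{n+1}(0)$. The remaining translation, to $\varphi_n(0)$, preserves the law by (3) with $z=-1$. Finally, $(\eta_n)_{n\ge0}$ and $(\psi_n)_{n\ge0}$ determine each other, and so do $(\eta_n)_{n<0}$ and $(\psi_n)_{n<0}$. ∎

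The *reflected field*, with stream function $-\psi(x,-z)$, has flow $\varphi_{-z}$. It satisfies (H1)–(H3) with the same $D$, $m$ and $\lambda$. This follows from Lemma 2.1 and the identity $\|M^{-1}\|=\|M\|$ in $SL_2(\mathbf R)$.

**Lemma 2.2.** *For $N\ge1$ let $F=\xi\cdot\varphi_N(0)$ and $a(r)=\mathbb E[F(0)F(r)]$. Then $\mathbb EF=0$ and $a(0)=N\sigma^2$. The function $a$ is continuous and compactly supported, and $\int a(r)\,dr=0$.*

*Proof.* We have $\xi\cdot b=\operatorname{div}_x(\psi\xi')$ with $\xi'=(\xi_2,-\xi_1)$. Since $\varphi_z$ preserves area,
$$F(x)=\int_0^N(\xi\cdot b)(\varphi_z(x),z)\,dz=\operatorname{div}\Psi(x),\qquad \Psi(x)=\int_0^N\psi(\varphi_z(x),z)\,d\varphi_z(x)^{-1}\xi'\,dz.$$
The field $\Psi$ is stationary and bounded in $C^1$, so $\mathbb EF=0$. Lemma 2.1 then gives $a(0)=N\sigma^2$.

Both $F(x)$ and $\Psi(x)$ depend only on $\psi$ within a bounded distance of $x$. Hence $r\mapsto\mathbb E[F(0)\Psi(r)]$ is $C^1$ with compact support. Its divergence is $a$. ∎

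The next lemma gives the rate at which neighbouring leaves separate.

**Lemma 2.3.** *We have $\lambda>0$. For every $\delta>0$ and every sufficiently large $N$ there is $\rho>0$ such that*
$$(\lambda-\delta)N\le\mathbb E\ln\frac{|\varphi_N(r)-\varphi_N(0)|}{|r|}\le(\lambda+\delta)N,\qquad 0<|r|\le\rho.\tag{4}$$

*Proof.* By Lemma 2.1, $d\varphi_N(0)$ is a product of bounded i.i.d. matrices in $SL_2(\mathbf R)$. Let $G$ be the closed group generated by the support of their law. We use Furstenberg's theorem [3, Part A, Chapters II–III]: if $G$ is noncompact and preserves no finite nonempty set of lines, then $\lambda>0$, and $N^{-1}\mathbb E\ln|d\varphi_N(0)e|\to\lambda$ uniformly over unit vectors $e$.

Suppose that $G$ preserves a finite set of lines. Almost surely $d\varphi_1(x)$ permutes them for all $x$, and by continuity the permutation does not depend on $x$. So $\varphi_1$ maps straight lines in one of these directions to straight lines. Its displacement is bounded, so the direction is unchanged. The normal component of $\varphi_1(x)-x$ is then constant along that direction. By (H2) it is independent of itself, hence deterministic. This contradicts (H3).

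If $G$ is compact, it preserves a Euclidean norm. Stationarity gives $\mathbb E\,d\varphi_1(0)=I$, so strict convexity forces $d\varphi_1(0)=I$ almost surely. This was just excluded.

Finally, $\varphi_N(r)-\varphi_N(0)=d\varphi_N(0)r+O_N(|r|^2)$ and $|d\varphi_N(0)r|\ge e^{-CN}|r|$. These give (4). ∎

From now on fix $0<\delta<\min(\lambda,1/4)$. Fix also $N$ and $\rho$ for which (4) holds for both the field and its reflection. Constants may depend on these choices.

**Corollary 2.4.** *Let $n=\lfloor(1-4\delta)|\ln\varepsilon|/(\lambda+\delta)\rfloor$. For $|r|\le\varepsilon^{1-\delta}$,*
$$\mathbb P\Big(\sup_{|z|\le n}|\varphi_z(r)-\varphi_z(0)|>\varepsilon^\delta\Big)\le C\varepsilon^c.$$

*Proof.* Let $r\ne0$. The separations $r_k=\varphi_{kN}(r)-\varphi_{kN}(0)$ form a Markov chain. By (4), the process $\ln|r_k|-kN(\lambda+\delta)$, stopped when $|r_k|>\rho$, is a supermartingale with bounded increments. By Azuma's maximal inequality, it rises by more than $\delta|\ln\varepsilon|$ within $n/N$ steps with probability at most $\varepsilon^c$.

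Outside this event, $|r_k|\le\varepsilon^{2\delta}$ for all $k\le n/N$, and no stopping occurs. Between multiples of $N$ the separation changes by a bounded factor. For negative $z$, use the reflected field. ∎

We now express the energy through values on horizontal planes.

**Lemma 2.5.** (a) *Let $v(x)$ be a bounded Lipschitz stationary field, and let $e=f+Uv-v$. Then*
$$\kappa_\varepsilon(\xi)\le\mathbb E[e^2/R]+C\varepsilon^2(1+\|v\|_\infty+\|\nabla v\|_\infty)^2.$$

(b) *Let $u$ be admissible and $v=u(\cdot,0)$. Put $W=s_0(N)$ and $e=F+U^Nv-v$. Then*
$$\mathbb E[e^2/W]\le\frac{N\mathcal E_\varepsilon(u)}{1-\varepsilon^2},\qquad \langle v,(1-S_\varepsilon)v\rangle\le C(\mathcal E_\varepsilon(u)+\varepsilon^2).$$

*Proof.* By (3), the energy may be computed along the line $(\varphi_z(0),z)$, $0\le z\le1$.

(a) In the first layer set
$$T(\varphi_z(x),z)=\xi\cdot x+v(x)+e(x)\,s_x(z)/R(x),$$
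and extend $u=T-\xi\cdot x$ equivariantly. The definition of $e$ makes $u$ continuous across the planes $z\in\mathbf Z$. The map $(x,z)\mapsto(\varphi_z(x),z)$ is bi-Lipschitz on the layer, so $|\nabla T|\le C(1+\|v\|_\infty+\|\nabla v\|_\infty)$. Also $B\cdot\nabla T=|B|^2e/R$. Hence the integral of $(B\cdot\nabla T)^2/|B|^2$ along the line equals $e^2/R$.

(b) Here $e=\int_0^N(B\cdot\nabla T)(\varphi_z(0),z)\,dz$, and the first bound is the Cauchy–Schwarz inequality.

For the second, let $\bar T(x)=\int_0^1T(\varphi_z(x),z)\,dz$. Then
$$\|T(x,0)-\bar T(x)\|\le C\mathcal E_\varepsilon(u)^{1/2},\qquad \|\nabla\bar T(x)\|\le C\mathcal E_\varepsilon(u)^{1/2}/\varepsilon.$$
Thus $\|v(r)-v(0)\|^2\le C(\mathcal E_\varepsilon(u)+\varepsilon^2)$ for $|r|\le\varepsilon$. The average of the left side against the kernel of $S_\varepsilon$ is $2\langle v,(1-S_\varepsilon)v\rangle$. ∎

## 3. Averaging along the field lines

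*The trial temperature.* We assign to each point the average of $\xi\cdot x$ over a window of its own leaf. By Corollary 2.4, a window of logarithmic length is short enough for the transversal perturbation to cost almost nothing.

**Lemma 3.1.** *We have*
$$\limsup_{\varepsilon\to0}|\ln\varepsilon|\,\kappa_\varepsilon(\xi)\le\frac{\sigma^2(\lambda+\delta)}{2m(1-\delta)(1-4\delta)}.$$

*Proof.* Take $n$ from Corollary 2.4. Put $L=(1-\delta)mn$ and $\ell=\varepsilon^{1-\delta}$, and define
$$v(x)=\frac1{2L}\int_{-L}^L\xi\cdot\big(\varphi_{Z_x(s)}(x)-x\big)\,ds.$$
Then $|v|\le CL$.

Passing through one layer shifts the window by the resistance $R$. With $\gamma(s)=\xi\cdot\varphi_{Z_0(s)}(0)$, we therefore have
$$e_0:=f+Uv-v=\frac1{2L}\int_0^R\big(\gamma(L+s)-\gamma(-L+s)\big)\,ds.$$
Let $n_\pm$ be the first $k$ for which $R_{\pm1}+\dots+R_{\pm k}\ge L$. Since $1\le R_k\le C$, these are bounded stopping times and $Z_0(\pm L)=\pm n_\pm+O(1)$. Hence
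$$e_0=\frac{R\,\Delta+O(1)}{2L},\qquad \Delta=\sum_{k=1}^{n_+}f_k+\sum_{k=1}^{n_-}f_{-k}.$$
The two sums and $R$ are independent. By Wald's identities, $\mathbb En_\pm=L/m+O(1)$, and the sums are centred with variances $\sigma^2\mathbb En_\pm$. It follows that
$$\mathbb E[e_0^2/R]=\frac{\sigma^2+o(1)}{2L}.\tag{5}$$

We next compare neighbouring leaves. Fix $|r|\le\ell$. By Hoeffding's inequality and Corollary 2.4, outside an event of probability $C\varepsilon^c$ we have $|Z_0(\pm L)|\le n-1$, and the lines through $0$ and $r$ stay $\varepsilon^\delta$-close for $|z|\le n$.

In that case $|s_r-s_0|\le Cn\varepsilon^\delta$ on $[-n,n]$, so $|Z_r-Z_0|\le Cn\varepsilon^\delta$ on $[-L,L]$. Consequently $|v(r)-v(0)|\le Cn\varepsilon^\delta$. Using $|v|\le CL$ on the exceptional event, and decreasing $c$, we get
$$\|S_\ell v-v\|\le C\varepsilon^c.$$

Now apply Lemma 2.5(a) to $S_\ell v$. The corresponding $e$ differs from $e_0$ by $O(\varepsilon^c)$ in $L^2$. The remaining term is $O(\varepsilon^2L^2/\ell^2)=O(L^2\varepsilon^{2\delta})$. The lemma follows from (5). ∎

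*The trial current.* Write $V=U^N$ and $S=S_\varepsilon$. The series in the next lemma describes a steady passive scalar with source $F$, transported along the lines and smoothed at scale $\varepsilon$ after every $N$ layers.

**Lemma 3.2.** *The terms of $\theta=\sum_{k\ge0}(VS)^kF$ are centred and orthogonal, and*
$$\|\theta\|^2\le\frac{\sigma^2|\ln\varepsilon|}{\lambda-\delta}+C.$$

*Proof.* The term $(VS)^kF$ averages the displacement field of the slab $kN\le z<(k+1)N$ against a measure determined by the layers $0,\dots,kN-1$. Given those layers, it has mean zero. This proves the first assertion.

Let $\zeta$ be independent of the field, with density the kernel of $S^2$. It is radially symmetric, $|\zeta|\le2\varepsilon$, and $\mathbb E\ln(1/|\zeta|)=|\ln\varepsilon|+O(1)$. Consider the Markov chain $(r_k)$ on $\mathbf R^2$ with transition operator
$$Ph(r)=\mathbb E\,h\big(\varphi_N(r)-\varphi_N(0)+\zeta\big).$$
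Suppose that $g$ depends only on the layers of nonnegative index and has covariance function $h$. By independence of the layers, $VSg$ has covariance function $Ph$. Therefore
$$\|(VS)^kF\|^2=P^ka(0).\tag{6}$$
We sum these numbers by solving a Poisson equation for $P$, using Nummelin's splitting [15].

Put $Y(x)=\varphi_N(x)-x$. Decrease $\rho$ so that $a\ge0$ on the *core* $\{|r|\le\rho\}$. Choose $\rho_0>\rho$ so that $Y(r)$ and $Y(0)$ are independent for $|r|>\rho_0$. Choose $\rho_1$ so that $\rho_1-\rho_0-1$ bounds the steps of the chain. Let $\mathcal A=\{\rho<|r|\le\rho_1\}$.

*Step 1: time spent in $\mathcal A$.* For $|r|>\rho_0$, the increment has the law of $Y'-Y''+\zeta$, where $Y',Y''$ are independent copies of $Y(0)$. By (H3) and Lemma 2.1, the law of $Y(0)$ dominates a nonzero measure with bounded density. So the law of $Y'-Y''$ dominates one with a continuous density that is positive at $0$. Thus, uniformly in small $\varepsilon$, the law of the increment dominates $c\,\mathrm{Leb}$ on a fixed disc about $0$.

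It follows that there are a small disc $\mathcal D\subset\{\rho_0<|r|\le\rho_1\}$ and $\beta\in(0,1)$, independent of $\varepsilon$, such that
$$Q(r,\cdot)=P(r,\cdot)-\beta\mathbf 1_{\mathcal D}(r)\,\nu\ge0,$$
where $\nu$ is the uniform law on $\mathcal D$. We regard $Q$ as a chain that is killed with probability $\beta$ at each visit to $\mathcal D$.

For $\rho\le|r|\le\rho_0$, the increment is centred and has second moment at least $\mathbb E|Y(r)-Y(0)|^2$. This continuous function has no zero with $r\ne0$. Indeed, a zero would give $Y(kr)=Y(0)$ almost surely for all $k$, making $Y(0)$ deterministic. Since the steps are bounded, $|r|^2$ therefore increases by a fixed amount with probability bounded below.

So, with probability bounded below, the chain reaches $\{\rho_0<|r|\le\rho_1\}$ in a bounded number of steps. From there, a bounded number of small steps within $\{|r|>\rho_0\}$ lead it to $\mathcal D$, again with probability bounded below. Hence from any point of $\mathcal A$ it is killed within $C$ steps with probability at least $c$. We conclude that
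$$\sum_{k\ge0}Q^k(r,\mathcal A)\le C\qquad\text{for all }r.\tag{7}$$

*Step 2: time spent in the core.* The function $\ln|\cdot|$ is subharmonic, so adding $\zeta$ does not decrease its mean. By (4),
$$\mathbb E_r\ln|r_1|\ge\ln|r|+(\lambda-\delta)N,\qquad 0<|r|\le\rho.$$
By optional stopping, the mean exit time from the core is at most $\ln(\rho_1/|r|)/((\lambda-\delta)N)$.

The core can be entered only from $\mathcal A$. Since $\varphi_N$ is bi-Lipschitz, the entry point satisfies $|r|\ge c$. By (7), the sojourns in the core that begin with such an entry have bounded total mean length.

Thus $H=\sum_kQ^ka$ converges absolutely, and $|H(r)|\le C(1+\ln_+(1/|r|))$ for $r\ne0$. The chain started at $0$ has $r_1=\zeta$. Recall that $|a|\le N\sigma^2$, that $a\ge0$ on the core, and that $a=0$ for $|r|>\rho_0$. We obtain
$$H(0)\le\frac{\sigma^2|\ln\varepsilon|}{\lambda-\delta}+C,\qquad H\ge-C.\tag{8}$$

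*Step 3: the Poisson equation.* Outside $\{|r|\le\rho_1\}$ the chain is a centred planar random walk with bounded steps, whose support generates $\mathbf R^2$. Such a walk hits every disc almost surely [5]. By Steps 1 and 2, the killed chain spends finite time in $\{|r|\le\rho_1\}$. It is therefore killed almost surely:
$$\beta\sum_{k\ge0}Q^k(r,\mathcal D)=1\qquad\text{for all }r.\tag{9}$$

Lebesgue measure $\Lambda$ is $P$-invariant, because $\varphi_N$ preserves area. Iterating $\Lambda=\Lambda Q+\beta\Lambda(\mathcal D)\nu$ gives
$$\Lambda=\beta\Lambda(\mathcal D)\sum_{k\ge0}\nu Q^k+\Lambda_\infty,$$
where $\Lambda_\infty$, the decreasing limit of $\Lambda Q^k$, is $Q$-invariant. Evaluating on $\mathcal D$ and using (9) gives $\Lambda_\infty(\mathcal D)=0$. Integrating (9) against $\Lambda_\infty$ then gives $\Lambda_\infty=0$.

So $\sum_k\nu Q^k$ is a multiple of Lebesgue measure, and $\nu(H)=0$ by Lemma 2.2. Consequently $a=H-QH=H-PH$. For every $K$,
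$$\sum_{k<K}P^ka(0)=H(0)-P^KH(0)\le H(0)+C.$$
Together with (6) and (8), this proves the lemma. ∎

**Lemma 3.3.** *There is $j\in L^2(\mathbb P)$ such that*
$$\langle F,j\rangle=N\sigma^2,\qquad \mathbb E[Wj^2]\le\frac{2Nm\sigma^2|\ln\varepsilon|}{\lambda-\delta}+C,$$
*and $|\langle Vv-v,j\rangle|\le C\langle v,(1-S)v\rangle^{1/2}$ for all $v\in L^2(\mathbb P)$.*

*Proof.* Let $\theta$ be as above and let $\theta'=\sum_{k\ge0}(V^{-1}S)^kV^{-1}F$. Up to sign, $\theta'$ is the series of Lemma 3.2 for the reflected field, so it obeys the same bound. We have
$$\theta=F+VS\theta,\qquad \theta'=V^{-1}F+V^{-1}S\theta'.\tag{10}$$
Define
$$j=\theta+S\theta'=F+VS\theta+S\theta'.$$

The pair $(F,W)$ depends on $\eta_0,\dots,\eta_{N-1}$. The centred variables $VS\theta$ and $S\theta'$ depend on $(\eta_k)_{k\ge N}$ and $(\eta_k)_{k<0}$, respectively. By independence, $\langle F,j\rangle=N\sigma^2$ and
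$$\mathbb E[Wj^2]=\mathbb E[WF^2]+Nm\big(\|S\theta\|^2+\|S\theta'\|^2\big).$$
Lemma 3.2 now gives the second assertion.

By (10), $(V^{-1}-1)j=(1-S)(\theta'-\theta)$. Since $0\le S\le1$ and $F\perp VS\theta$,
$$\langle\theta,(1-S)\theta\rangle\le\|\theta\|^2-\|S\theta\|^2=N\sigma^2,$$
and likewise for $\theta'$. The last assertion follows from the Cauchy–Schwarz inequality for the nonnegative form $1-S$. ∎

## 4. The Rechester–Rosenbluth law

**Theorem 4.1.** *Assume (H1)–(H3). Then $\lambda>0$, the matrix $D$ is positive definite, and for every $\xi\in\mathbf R^2$,*
$$\lim_{\varepsilon\to0}|\ln\varepsilon|\,\kappa_\varepsilon(\xi)=\frac{\lambda}{m}\,\xi\cdot D\xi.$$

*Proof.* Positivity was shown in Section 2, and the case $\xi=0$ is trivial. Lemma 3.1, with $\delta\to0$, gives the upper bound.

For the lower bound, choose an admissible $u$ with $\mathcal E_\varepsilon(u)\le\kappa_\varepsilon(\xi)+\varepsilon$. By the upper bound, $\mathcal E_\varepsilon(u)\to0$. Let $v$ and $e=F+Vv-v$ be as in Lemma 2.5(b), so that $\langle v,(1-S)v\rangle\to0$. Lemma 3.3 gives $\langle e,j\rangle=N\sigma^2+o(1)$. Hence
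$$N^2\sigma^4+o(1)\le\mathbb E[e^2/W]\;\mathbb E[Wj^2]\le\frac{N(\kappa_\varepsilon(\xi)+\varepsilon)}{1-\varepsilon^2}\left(\frac{2Nm\sigma^2|\ln\varepsilon|}{\lambda-\delta}+C\right).$$
Therefore
$$\liminf_{\varepsilon\to0}|\ln\varepsilon|\,\kappa_\varepsilon(\xi)\ge\frac{\sigma^2(\lambda-\delta)}{2m}.$$
Let $\delta\to0$ and recall that $\sigma^2=2\,\xi\cdot D\xi$. ∎

**Remark 4.2.** The limit does not change when $\varepsilon$ is multiplied by a constant, and (2) is monotone in the matrix. So the term $\varepsilon^2I$ may be replaced by $\varepsilon^2$ times any bounded, uniformly positive definite, stationary matrix field.

### 4.1. A detailed example

In each layer take an independent Poisson process of intensity $p$ in the plane. Delete every point that has another point within distance $2$. The remaining points have intensity $p_0=pe^{-4\pi p}$. Let $g(|x|)$ be a nonzero smooth radial function supported in the unit disc, and set
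$$\psi_n(x,z)=\sum_y g(|x-y|),$$
where $y$ runs over the remaining points of layer $n$. Each layer consists of disjoint twisted flux tubes, so (H1) and (H2) hold.

A tube rotates the circle of radius $s$ about its axis by the angle $\alpha(s)=g'(s)/s$. Given that the origin lies in a tube, the centre $y$ is uniform in the unit disc, and $\varphi_1(0)=(1-e^{i\alpha(|y|)})y$ in complex notation. This smooth map of $y$ commutes with rotations, and its modulus $2s|\sin(\alpha(s)/2)|$, $s=|y|$, is not constant. Its Jacobian is therefore nonzero on an open set, which proves (H3). Theorem 4.1 gives
$$\kappa_\varepsilon(\xi)\sim\frac{\lambda|\xi|^2}{|\ln\varepsilon|}\cdot\frac{2\pi p_0\int_0^1s^3\sin^2(\alpha(s)/2)\,ds}{1+2\pi p_0\int_0^1s\,g'(s)^2\,ds}.$$

### 4.2. Deterministic fields

Let $M$ be a closed connected Riemannian three-manifold, with its volume measure normalized. Let $B$ be a smooth, nowhere vanishing, divergence-free field. The imposed gradient is now a smooth closed one-form $\omega$ with $\int\omega(B)=0$, and
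$$\kappa_\varepsilon(\omega)=\inf_{u\in C^\infty(M)}\int_M(\omega+du)\cdot A_\varepsilon(\omega+du).$$

Put $m=\int|B|^2$. Parametrizing the lines by resistance gives the flow $\varphi_t$ of $X=B/|B|^2$, which preserves the probability measure $\mu=|B|^2\mathrm{vol}/m$. In this subsection $f=\omega(X)$, $U_tg=g\circ\varphi_t$, and norms refer to $L^2(\mu)$. The function $f$ has mean zero, and the energy above equals
$$(1-\varepsilon^2)\,m\|f+Xu\|^2+\varepsilon^2\int_M|\omega+du|^2.$$

**Theorem 4.3.** *Suppose that $\varphi_t$ is a topologically mixing Anosov flow. Let $\lambda$ be its positive Lyapunov exponent for $\mu$, and let $\sigma^2=\int_{\mathbf R}\langle f,U_tf\rangle\,dt$. Then*
$$\lim_{\varepsilon\to0}|\ln\varepsilon|\,\kappa_\varepsilon(\omega)=m\lambda\sigma^2/2.$$

Here $\lambda$ and $\sigma^2$ are measured per unit resistance, which accounts for the position of $m$. For $|B|=1$ the result is exactly (1), with $D=\sigma^2/2$. An example is the geodesic field of a closed negatively curved surface, with $\omega$ lifted from the surface.

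Besides bounded distortion along stable and unstable curves, we use three known facts about such flows.

* **(A1)** Correlations of Lipschitz functions $g,h$ are at most $Ce^{-c|t|}\|g\|_{\rm Lip}\|h\|_{\rm Lip}$ in absolute value [17].
* **(A2)** For a Hölder function and $\delta>0$, the set where its average over a time $t$ differs from its mean by more than $\delta$ has measure at most $Ce^{-ct}$ [13]. This applies to the infinitesimal expansion rates along $E^u$ and $E^s$, whose means are $\lambda$ and $-\lambda$.
* **(A3)** The weak stable and weak unstable foliations are $C^{1+\alpha}$ for some $\alpha>0$ [10].

*Proof.* Let $S_\ell$ have as kernel a smooth bump function of $\operatorname{dist}/\ell$, normalized so that $S_\ell1=1$. Then $\|S_\ell u-u\|\le C\ell\|du\|$. Both $S_\ell$ and $S_\ell^*$ are uniformly bounded on $L^\infty$, and they map $L^\infty$ to Lipschitz functions with norm at most $C/\ell$. By (A1), the function $j=\int_{-L}^LU_tf\,dt$ satisfies
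$$\|j\|^2=2L\sigma^2+O(1),\qquad \langle f,j\rangle\to\sigma^2\quad(L\to\infty).\tag{11}$$

*Upper bound.* Take $L=(1-4\delta)|\ln\varepsilon|/(\lambda+\delta)$ and $\ell=\varepsilon^{1-\delta}$. As in Lemma 3.1, put
$$v=\frac1{2L}\int_{-L}^L\int_0^sU_tf\,dt\,ds,\qquad\text{so that}\qquad f+Xv=\frac j{2L}.$$

By (A2), for $y$ outside a set of measure $C\varepsilon^c$, we have $\|d\varphi_t(y)\|\le Ce^{(\lambda+\delta)L}$ for all $|t|\le L$. Consider the $\ell$-ball about such a point. As long as its images have diameter at most $\varepsilon^\delta$, the integrated expansion rates of its points differ by $o(1)$. The diameter is then at most $C\ell e^{(\lambda+\delta)L}=C\varepsilon^{3\delta}$. By continuity this bound persists for all $|t|\le L$. Since $|v|\le CL$, it follows that $\|S_\ell v-v\|\le C\varepsilon^c$.

Set $u=\int_0^1U_t\big(S_\ell v+(1-t)f\big)\,dt$. Then $|du|\le CL/\ell$ and
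$$f+Xu=\frac1{2L}\int_0^1U_tj\,dt+(U_1-1)(S_\ell v-v).$$
By (11), $\kappa_\varepsilon(\omega)\le m(\sigma^2+o(1))/(2L)$. Let $\delta\to0$.

*Lower bound.* We may assume $\sigma>0$. Now take
$$L=(1+2\delta)|\ln\varepsilon|/\lambda,\qquad L'=(1+\delta)|\ln\varepsilon|/\lambda.$$
Define $\Sigma=L\int_0^{1/L}U_tS_\varepsilon\,dt$ and $w=\Sigma^*U_Lf$. We first show that
$$\|w\|\le L^{-2}.\tag{12}$$

The functions $w$ and $g=\Sigma w$ are bounded and $(C/\varepsilon)$-Lipschitz, and $|Xg|\le CL$. Moreover,
$$\|w\|^2=\int GH\,d\mu,\qquad G=U_{-L'}g,\quad H=U_{L-L'}f.$$
By (A3), we can cover $M$ by finitely many $C^{1+\alpha}$ charts $(y_1,y_2,y_3)$ in which the weak stable plaques are $\{y_1=\text{const}\}$ and the weak unstable plaques are $\{y_2=\text{const}\}$. Take a subordinate smooth partition of unity, and cut the charts into cubes of side $h=L^{-K}$.

Within a cube, $H$ varies by $O(h)$ on each weak stable plaque. By (A2), we have $\|d\varphi_{-L'}|_{E^u(y)}\|\le\varepsilon^{1+\delta/2}$ outside a set of measure $C\varepsilon^c$. Let $y$ be outside this set, and let $y'$ lie in the same cube and the same weak unstable plaque. Join them by an unstable arc and a flow segment, both of length $O(h)$. Bounded distortion gives
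$$|G(y')-G(y)|\le C(\varepsilon^{\delta/2}+Lh).$$

Up to these errors, on each cube $H$ depends only on $y_1$ and $G$ only on $y_2$. The coordinate average of $GH$ is thus the product of their averages, up to the same errors. The density of $\mu$ and the partition of unity vary by $O(h^\alpha)$ on a cube. Finally, the $\mu$-integral of $H$ over a cube is $O(\varepsilon^c)$. To see this, approximate the indicator of the cube by a function whose Lipschitz constant is a small power of $1/\varepsilon$, and apply (A1) at time $L-L'=\delta|\ln\varepsilon|/\lambda$.

Summing over the $O(L^{3K})$ cubes yields
$$\|w\|^2\le C(Lh+h^\alpha+L^{3K}\varepsilon^c).$$
For a sufficiently large fixed $K$, this proves (12).

Now choose $u$ of mean zero with energy at most $\kappa_\varepsilon(\omega)+\varepsilon$. By the upper bound, $\|Xu\|\le C$ and $\varepsilon\|du\|\to0$. Poincaré's inequality gives $\|u\|\le C/\varepsilon$. Since $\|u-\Sigma u\|\le\|Xu\|/L+C\varepsilon\|du\|\to0$, we have
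$$\langle u,U_Lf\rangle=\langle u,w\rangle+o(1).$$
For $t=K'|\ln\varepsilon|$, (12) gives $|\langle u-U_tu,w\rangle|\le t\|Xu\|\,\|w\|\to0$. Hence
$$\langle u,U_Lf\rangle=\langle U_tS_\varepsilon u,w\rangle+o(1).$$
The function $S_\varepsilon u$ has mean $o(1)$ and Lipschitz norm at most $C\varepsilon^{-5}$. By (A1), the right side tends to zero if $K'$ is large. Reversing time gives $\langle u,U_{-L}f\rangle\to0$ as well. Therefore
$$\langle f+Xu,j\rangle=\langle f,j\rangle-\langle u,U_Lf-U_{-L}f\rangle\to\sigma^2.$$
By (11) and the Cauchy–Schwarz inequality, $\|f+Xu\|^2\ge(\sigma^2-o(1))/(2L)$. Letting $\delta\to0$ completes the proof. ∎
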